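\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{{\bf R}}
\newcommand{\re}{\operatorname{Re}}
\title{The Number of Inflection Points of an Almost Highest Water Wave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider smooth symmetric gravity waves whose crests are close to
stagnation. Formal asymptotics and computations have long indicated that
the slope of such a wave oscillates about $30^\circ$ more and more often
as the highest wave is approached. We prove this, and we count the
oscillations. If $q_0$ is the fluid speed at the crest of an
irrotational wave, in natural units, then the number of inflection
points between crest and trough is $c\log(1/q_0^3)+O(1)$, for an
explicit constant $c=0.1012\ldots$ The error is bounded uniformly over
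all depths and wavelengths, solitary waves included. We also treat
periodic waves with vorticity which converge to a wave with a Stokes
corner. If the vorticity at the surface is nonzero then the same law
holds, but the constant drops to $0.0568\ldots$
\end{abstract}

\section{Introduction}

A {\it steady gravity wave\/} consists of a fluid domain
$\Omega=\{-D<Y<\eta(X)\}$ and a stream function $\psi>0$ on $\Omega$,
constant on the bed $Y=-D$, such that
\begin{equation}\label{WAVE}
\Delta\psi=-\gamma(\psi)\ \text{ in }\Omega,\qquad
\psi=0\ \text{ and }\ |\nabla\psi|^2+2Y=0\ \text{ on }Y=\eta(X).
\end{equation}
Here $\gamma$ is the {\it vorticity function\/}, and gravity has been
scaled to $1$. The wave is {\it irrotational\/} if $\gamma=0$. We write
$q=|\nabla\psi|$ for the speed on the surface and $\theta=-\arctan\eta_X$
for the angle at which the surface descends.

G. G. Stokes conjectured that the highest irrotational wave, whose crest
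is a stagnation point, has a corner of $120^\circ$ and is convex between
its crests. In \cite{AFT} and \cite{P}, C. Amick, L. Fraenkel, J. Toland
and P. Plotnikov establish the corner. In \cite{PT}, Plotnikov and Toland
construct a highest wave on deep water which is convex. On this wave,
$\theta$ falls steadily from $\pi/6$ to $0$. One might expect a nearby
smooth wave to be the same curve with its tip rounded off, and so to
have one inflection point on each side. The evidence says otherwise.
\begin{itemize}
\item In \cite{LF}, M. Longuet-Higgins and M. Fox study the flow near an
almost stagnant crest by formal and numerical methods. They find a slope
which performs damped oscillations about $30^\circ$.
\item In \cite{CG}, G. Chandler and I. Graham compute periodic waves and
see the number of oscillations grow as the crest slows down. They liken
this to the Gibbs phenomenon.
\item In \cite{DHS}, S. Dyachenko, V. Hur and D. Silantyev resolve six
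inflection points. They see the same oscillations with constant
vorticity, but there the new ones appear later.
\end{itemize}

The growth in the number of inflection points has remained a numerical
observation; see \cite[\S 2 and \S 4]{SURVEY}. In \cite{M2}, J. McLeod
proves that $\theta$ exceeds $\pi/6$ somewhere. We know of no proof that
there is even a second overshoot. In a related direction, the Morse
index is known to be unbounded near the highest wave \cite{BDT}, and
J. Li and S. Yang \cite{LY} have recently proved that the rescaled crest
on deep water has a unique limit, which governs the fastest
instabilities.
\\\\
\noindent
{\bf Definition:\/}
A wave is {\it monotone\/} if it has the following properties.
\begin{itemize}
\item $\eta$ and $\psi$ are smooth up to the surface, and $q>0$ there.
\item $\eta$ and $\psi$ are even in $X$.
\item $\eta_X<0$ on $(0,\Lambda)$. Here either the wave has period
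$2\Lambda$, or $\Lambda=\infty$ and the wave is solitary.
\item If one of $D,\Lambda$ is infinite then the other is finite,
$\gamma=0$, and the flow tends to a uniform stream at infinity.
\end{itemize}

Let ${\cal I}$ be the number of zeros of $\eta_{XX}$ in $(0,\Lambda)$, and
let ${\cal J}$ be the number of points of $(0,\Lambda)$ where
$\theta=\pi/6$. Let $q_0$ be the speed at the crest. For an irrotational
wave, let $Q$ be the smaller of two quantities: the flux, and the
difference in velocity potential between crest and trough. The ratio
$Q/q_0^3$ is scale invariant. Finally, let $\omega=0.714\ldots$ and
$\beta=0.802\ldots$ be the smallest positive roots of
\begin{equation}\label{ROOTS}
\sqrt3\,\omega\tanh(\pi\omega/2)=1,\qquad
\tan(\pi\beta/2)=\sqrt3\,(1+\beta).
\end{equation}
These numbers go back to \cite{LF} and to M. Grant \cite{G}
respectively. Our main result is the following.

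\begin{theorem}[Gibbs]\label{gibbs}
There is an absolute constant $C$ such that every irrotational monotone
wave with $Q/q_0^3\ge C$ satisfies
$$\Big|\,{\cal I}-\frac{\omega}{\pi}\,\frac{\beta}{1+\beta}\,
\log\frac{Q}{q_0^3}\,\Big|\le C.$$
The same estimate holds for ${\cal J}$.
\end{theorem}

The depth and the wavelength are arbitrary, and the wave need not lie on
any particular bifurcation branch. Vorticity at the surface changes the
constant.

\begin{theorem}[Vorticity]\label{vort}
Let $\gamma:\R\to\R$ be real analytic. Let $(\eta_n,\psi_n)$ be monotone
waves with vorticity function $\gamma$, such that $\Lambda_n$ and $D_n$
have finite positive limits $\Lambda_*$ and $D_*$ and the $\psi_n$ are
uniformly bounded. Suppose that $\eta_n\to\eta_*$ locally uniformly,
where $\min\eta_*>-D_*$ and $\eta_*$ has a Stokes corner:
$$\eta_*(X)=-|X|/\sqrt3+o(X)\qquad\text{as }X\to0.$$
Then, as $n\to\infty$, both ${\cal I}$ and ${\cal J}$ are at least
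$\frac{\omega}{4\pi}\log(1/q_0^3)-O(1)$. If $\gamma(0)\ne0$ then both are
equal to
$$\frac{\omega}{4\pi}\log\frac1{q_0^3}+O(1).$$
\end{theorem}

See \cite{V2} for background on such limits. In both theorems the lower
bounds come from simple zeros, so one may count sign changes instead of
zeros. For the steepest irrotational wave in \cite[Table 1]{DHS}, the
one with six inflection points, our main term is about $6.0$.

We outline the argument. Let $x$ be, roughly, the logarithm of the
conformal distance to the crest. The rounded tip has conformal size
$\nu$, comparable to $q_0^3$ in suitable units, and we put
$\ell=\log(1/\nu)$. We call the interval $-\ell\le x\le0$ the
{\it neck\/}. On the neck we prove that
\begin{equation}\label{SKETCH}
3\theta-\frac\pi2=\re\big(Ae^{(-1+i\omega)(x+\ell)}\big)+Be^{\alpha x}
+\text{smaller terms},
\end{equation}
with $\alpha=\beta$ in the Gibbs Theorem and $\alpha=1/3$ in the
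Vorticity Theorem. The first term comes from the tip and the second from
the body of the wave. If $A$ and $B$ stay away from $0$, then the first
term dominates on an interval of length $\alpha\ell/(1+\alpha)+O(1)$, and
there it produces zeros with spacing $\pi/\omega$. This accounts for both
constants.

The heart of the matter is that $A$ stays away from $0$. Otherwise the
limiting tip would approach the corner so quickly that Plancherel's
theorem and Hardy's inequality, applied with one and the same weight,
would contradict each other. The term $Be^{\alpha x}$ is known for the
highest wave itself. In the irrotational case Amick and Fraenkel
\cite{AF} derive it and McLeod \cite{M1} proves that $B\ne0$. With
vorticity it is found by V. Kozlov and E. Lokharu \cite{KL}. We need it
uniformly for smooth waves, and we include proofs.

In \S 2 we rewrite the problem as a convolution equation. In \S 3 we
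prove estimates which are uniform as $\nu\to0$. In \S 4 we prove a
precise form of Equation \ref{SKETCH}. In \S 5 we show that the
coefficients do not degenerate. In \S 6 we count zeros. A reader who only
wants the Gibbs Theorem can skip \S 3.1 and \S 4.3.

\section{The Conformal Picture}

\subsection{Conventions}

We always work with a sequence of monotone waves, of one of two kinds.
\begin{itemize}
\item {\bf Case I:} The waves are irrotational and $Q/q_0^3\to\infty$.
We set $\alpha=\beta$.
\item {\bf Case V:} The waves are as in the Vorticity Theorem.
We set $\alpha=1/3$.
\end{itemize}
If either theorem failed, the error in it would tend to infinity along
such a sequence. So it is enough to bound the error along some
subsequence. We pass to subsequences freely and we drop the index $n$.
Positive constants $c,C$, and those implied by $O(\cdot)$, may depend on
the sequence but not on $n$.

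\subsection{The Equations}

Let $Z=X+iY$ be the symmetric conformal map from a strip
$\{\zeta=s+it:-H<t<0\}$ onto $\Omega$ which takes $0$ to the crest and
the rectangle $(0,L)\times(-H,0)$ to $\Omega\cap\{0<X<\Lambda\}$.
Following \cite{AFT} and \cite{AF}, we scale the rectangle so that it is
the image of the fourth quadrant of the $\sigma$-plane under
$$\zeta=\int_0^\sigma w,\qquad
w(\sigma)=(1+\sigma^2)^{-1/2}(1+m^2\sigma^2)^{-1/2},$$
for some $m\in[0,1]$. The positive real axis goes to the top side. Deep
water is the case $m=1$, and solitary waves are the case $m=0$. We always
have $\pi/2\le\min(L,H)\le2$.

We regard $\psi$ as a function of $\zeta$, so that
\begin{equation}\label{PSI}
\Delta\psi=-\gamma(\psi)|Z_\zeta|^2.
\end{equation}
Write $-\log Z_\zeta=\tau+i\theta$. This extends $\theta$ to a harmonic
function. It has values in $(0,\pi/2)$ on the rectangle and it vanishes
on the three lower sides. On the line $t=0$ define
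$$a=-\psi_t=q|Z_\zeta|,\qquad a_0=a(0),\qquad u=\log\frac a{a_0},\qquad
P=\frac{q^3}{3a_0},\qquad \nu=\frac{q_0^3}{3a_0}.$$
Since $q^2=-2Y$ and $Y_s=-|Z_\zeta|\sin\theta$, we have
\begin{equation}\label{BERN}
P_s=e^u\sin\theta,\qquad 3\tau=\log P-3u+\text{constant}.
\end{equation}
In Case I we have $\psi=-a_0t$. Hence $u=0$ and $Q=a_0\min(L,H)$, and
$\ell=\log(1/\nu)$ differs from $\log(Q/q_0^3)$ by a bounded amount.

On the top side we use the coordinate $x=\log\sigma\in\R$. Primes denote
derivatives with respect to $x$. The map $\log\sigma$ turns the rectangle
into a strip of width $\pi/2$. There $\theta$ is bounded and harmonic,
vanishes on the lower edge, and has the bounded normal derivative $\tau'$
on the upper edge. Hence $\theta=K*\tau'$, where
$$K(x)=\frac1\pi\log\coth\frac{|x|}2.$$
Thus Equation \ref{BERN} becomes
\begin{equation}\label{NEK}
3\theta=K*\Big(\frac{P'}P-3u'\Big),\qquad
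P(x)=\nu+\int_{-\infty}^xe^{y+u}\,w\sin\theta\,dy.
\end{equation}
When $u=0$ this is Nekrasov's equation. We use the transform
$\widehat F(z)=\int_\R e^{-zx}F(x)\,dx$. For $|\re z|<1$ we have
\begin{equation}\label{KHAT}
\widehat K(z)=\frac{\tan(\pi z/2)}z.
\end{equation}

\subsection{Two Known Results}

The first result is the key step in the proof of the Stokes conjecture.
It is proved in \cite{AFT} for $\theta\le\pi/3$, and in the form below by
E. Varvaruca \cite{V1}. See also \cite[Theorem 5.10]{V2}.

\begin{theorem}[Corner]
Suppose that $\theta$ solves Equation \ref{NEK} with $\nu=0$, $u=0$ and
$w=1$. If $\inf\theta>0$ and $\theta\le\pi/2$ then $\theta\equiv\pi/6$.
\end{theorem}

The second is due to H. Lewy \cite{L} when $\gamma=0$, and to
D. Kinderlehrer and L. Nirenberg \cite{KN} in general.

\begin{theorem}[Analyticity]
Suppose that $\gamma$ is real analytic, and that Equation \ref{WAVE}
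holds near a surface point at which $\nabla\psi\ne0$, with the surface
and $\psi$ smooth. Then the surface is real analytic near that point.
\end{theorem}

In this situation the conformal map extends across the surface, so
$\theta$ is an analytic function of $s$.

\section{Some Uniform Estimates}

\subsection{The Normal Derivative}

Vorticity enters Equation \ref{NEK} only through $u$. Our first task is
to control this function.

\begin{lemma}\label{normal}
In Case V the functions $\psi$ are bounded in $C^{1,1/3}$ on
$\{-1\le t\le0\}$, and $c\le a\le C$. Also, $q(s)$ stays away from $0$
for each fixed small $s>0$.
\end{lemma}

\begin{proof}
{\bf Compactness:}
A half period of $\Omega$ lies between two rectangles of width $\Lambda$
whose heights are bounded above and below. So its conformal modulus is
bounded above and below, and we may assume that $L$ and $H$ have finite
limits $L_*$ and $H_*$. The integral of $|Z_\zeta|^2$ over a period is an
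area, so it is bounded. Since $X$ is monotone on $t=0$, the length-area
lemma makes the functions $X$ equicontinuous there. The same then holds
for $Y=\eta(X)$. Now $X-\Lambda s/L$ and $Y$ are periodic harmonic
functions with zero Neumann data and constant Dirichlet data,
respectively, on the bed. Hence the maps $Z$ are equicontinuous on the
closed strip. Let $Z_*=X_*+iY_*$ be a limit. It is not constant, so it is
conformal in the interior and is not constant on any interval of $t=0$.
Since $\eta_*<0$ on $(0,\Lambda_*]$, this gives $Y_*<0$ on $(0,L_*]$. The
claim about $q$ follows.

{\bf Upper bound:}
Let $M=1+\max a$ and $\chi(t)=\sup_s|Z_\zeta(s+it)|$. As
$|(q^3)_s|\le3M$, the function $Y=-q^2/2$ has $C^{2/3}$ norm at most
$CM^{2/3}$ on $t=0$. Hence $\chi(t)\le CM^{2/3}|t|^{-1/3}$.
Equicontinuity also gives $|t|\chi(t)\to0$ as $t\to0$, uniformly in $n$.
Using Equation \ref{PSI}, we compare $\psi$ on $-1<t<0$ with a function
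of $t$ alone. For any $\epsilon>0$ this gives
$$M\le C+C\int_{-1}^0\chi^2\,dt\le
C_\epsilon+C\int_0^\infty\min\Big(\frac{M^{4/3}}{t^{2/3}},
\frac{\epsilon^2}{t^2}\Big)dt=C_\epsilon+4C\epsilon^{1/2}M.$$
Taking $\epsilon$ small we get $M\le C$. So $|\Delta\psi|\le C|t|^{-2/3}$.
After odd reflection in $t=0$, the integral of $|\Delta\psi|$ over a disk
of radius $r$ is $O(r^{4/3})$. Morrey's estimate for the Newtonian
potential now gives the $C^{1,1/3}$ bound.

{\bf Lower bound:}
Let $\psi_*$, $a_*$, $q_*$ be limits of $\psi$, $a$, $q$. We must rule
out a zero $s_1\in[0,L_*]$ of $a_*$. At such a zero we would have
$a_*\le C|s-s_1|^{1/3}$.

Suppose that $s_1=0$. Then $q_*^3\le C|s|^{4/3}$, so
$|Y_*|\le C|s|^{8/9}$ on $t=0$. By the Poisson formula,
$|Z_*(it)|=|Y_*(it)|\le C|t|^{8/9}$. Because of the corner,
$|\arg(iZ_*)|<3\pi/8$ near $0$. So the harmonic function
$\re(iZ_*)^{4/3}$ is positive there, and by Hopf's lemma it is at least
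$c|t|$ on $s=0$. But it is $O(|t|^{32/27})$, a contradiction.

Suppose that $s_1>0$. On $t=0$ we have $|Z_\zeta|=a/q\le Ca$ near $s_1$.
The integral of $|Z_\zeta|$ over a period is the length of the profile,
which is bounded. The subharmonic function $|Z_\zeta|$ lies below its
Poisson integral on $-1<t<0$. In the limit we get
$|\partial_\zeta Z_*|\le C|\zeta-s_1|^{1/3}$, and hence
$|\Delta\psi_*|\le C|\zeta-s_1|^{2/3}$, near $s_1$. Therefore the odd
reflection of $\psi_*$ is the sum of a harmonic function and a function
whose gradient is $O(|\zeta-s_1|^{5/3})$. (Subtract from the Newtonian
kernel its second order Taylor polynomial at $s_1$.) Since $a_*\ge0$
vanishes at $s_1$, we conclude that $a_*=O(|s-s_1|^{5/3})$.

On the other hand, $\re Z_\zeta>0$, so
$|Z_\zeta|^{-3/4}\le C\re Z_\zeta^{-3/4}$. By Cauchy's theorem the
integral of $Z_\zeta^{-3/4}$ over a period is the same on $t=0$ as on
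$t=-1$, where it is bounded. By Fatou's lemma $(q_*/a_*)^{3/4}$ is
integrable. This is impossible, as it exceeds $c|s-s_1|^{-5/4}$ near
$s_1$.
\end{proof}

In particular $\ell=\log(1/q_0^3)+O(1)$ in Case V. In both cases
$\ell\to\infty$.

\subsection{The Speed}

The numerical constant in the next lemma will matter in \S 5.

\begin{lemma}\label{twelve}
Suppose that $0<\theta\le\pi/2$ solves Equation \ref{NEK} with $u=0$,
$\nu>0$, and any bounded positive non-increasing $w$. Then
$P\ge e^xw/12$.
\end{lemma}

\begin{proof}
We use the variable $\sigma=e^x$. Fix $r>0$. Since
$\sin\theta\ge2\theta/\pi$, for $\sigma<r$ we have
$$\theta(\sigma)\ge\frac{2w(r)}{3\pi^2P(r)}\int_0^r
\log\Big|\frac{\sigma+\xi}{\sigma-\xi}\Big|\,\theta(\xi)\,d\xi.$$
Divide by $\theta(\sigma)$ and integrate over $(0,r)$. The kernel is
symmetric, its integral over $(0,r)^2$ is $2r^2\log2$, and
$\theta(\xi)/\theta(\sigma)+\theta(\sigma)/\theta(\xi)\ge2$. Hence
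$$P(r)\ge\frac{4\log2}{3\pi^2}\,rw(r)>\frac{rw(r)}{12}.\qedhere$$
\end{proof}

\begin{lemma}[Speed]
We have $c(\nu+e^x)\le P\le C(\nu+e^x)$ for $x\le0$.
\end{lemma}

\begin{proof}
Only the bound $P\ge ce^x$ needs an argument, and Lemma \ref{twelve}
gives it in Case I. In Case V, Lemma \ref{normal} gives
$|u(x)-u(y)|\le C|e^x-e^y|^{1/3}$. Since $|K'(x)|=1/(\pi|\sinh x|)$,
$$|K*u'(x)|=\Big|\int K'(x-y)\big(u(y)-u(x)\big)dy\Big|\le Ce^{x/3}.$$
Fix $R\ge1$ large, let $x_0\le-R$, and let $J=\log(P(x_0+1)/P(x_0))$. By
Equation \ref{NEK} we have $3\theta\ge K(1)(J-1/2)$ on $[x_0,x_0+1]$. In
particular $J\le C$. If $J\ge1$ then $\theta\ge c$ on this interval, and
so $P(x_0)=e^{-J}P(x_0+1)\ge ce^{x_0}$. If $J<1$ then $e^{-x}P$ is larger
at $x_0$ than at $x_0+1$. The bound now follows by induction, because it
holds on $[-R,0]$ by Lemma \ref{normal}.
\end{proof}

\subsection{Derivatives and Limits}

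\begin{lemma}\label{deriv}
Let $\rho=\min(1,\nu+s)$. For $0\le s\le L$ and $k\ge1$ we have
$$|\partial_s^k\theta|+|\partial_s^k\log P|\le C_k\rho^{-k},\qquad
|\partial_s^ku|\le C_k\rho^{1/3-k}.$$
\end{lemma}

\begin{proof}
Take the half-disk of radius $\rho/4$ about the given point $s_0$ and
magnify it by $1/\rho$. We shrink it a little at each step below, and we
measure $\tau$ and $\log P$ modulo constants. The Speed Lemma gives
$P\ge c\rho$, so $\log P$ is uniformly Lipschitz. In Case V, the function
$\widetilde\psi=\rho^{-4/3}(\psi+a(s_0)t)$ is bounded in $C^{1,1/3}$, and
its normal derivative is $\rho^{-1/3}(a(s_0)-a)$. Its Laplacian in the
new variable is $-\gamma(\psi)\rho^{2/3}e^{-2\tau}$, and
$\rho^{2/3}e^{-2\tau}=\rho^{2/3}a^2/q^2\le C$ at $s_0$.

Suppose that $\log P$ is bounded in $C^{k,1/3}$ and (in Case V) that
$\widetilde\psi$ is bounded in $C^{k+1,1/3}$. Then the boundary values of
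$\tau$ are bounded in $C^{k,1/3}$. Since $|\theta|\le\pi/2$, Privalov's
theorem and Schwarz reflection bound $\tau+i\theta$ in $C^{k,1/3}$ on the
half-disk. Now Equation \ref{BERN} gains one derivative for $\log P$, and
the Schauder estimate gains one for $\widetilde\psi$. The lemma follows
by induction.
\end{proof}

In terms of $x$, we have shown that
\begin{equation}\label{GLOBAL}
0\le P'/P\le C,\qquad |u|+|u'|\le C\min(1,e^{x/3})\qquad\text{on }\R,
\end{equation}
and that all derivatives of $\theta$, $\log P$ and $u$ are bounded on the
neck. These bounds let us pass to limits in Equation \ref{NEK} by
dominated convergence. We assume that $m$ converges, so that $L\to L_*$
and $H\to H_*$, and we single out two limits.
\begin{itemize}
\item The {\it inner limit\/} $\Theta(s)=\lim\theta(\nu s)$. The
convergence is smooth on compact subsets of $\R$. In logarithmic
coordinates, $\Theta$ is the limit of $\theta(x-\ell)$, and it solves
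Equation \ref{NEK} with $\nu=1$, $u=0$, $w=1$.
\item The {\it outer limit\/} $\theta_*(s)=\lim\theta(s)$. The
convergence is smooth on compact subsets of $(0,2L_*)$. In Case I it
solves Equation \ref{NEK} with $\nu=0$, $u=0$.
\end{itemize}
By the Speed Lemma the limiting functions $P$ are not constant. So
Equation \ref{NEK} shows that $\Theta$, and in Case I also $\theta_*$, is
positive for every $x\in\R$. The estimates in the proof of Lemma
\ref{deriv} hold on half-disks, so both limits come from smooth local
solutions of Equation \ref{WAVE} with $q>0$. (For the inner limit we
magnify the physical plane, and $\gamma$ is replaced by $0$.) By the
Analyticity Theorem, $\Theta$ and $\theta_*$ are analytic functions of
$s$ on $\R$ and on $(0,2L_*)$ respectively.

\section{The Neck}

\subsection{The Linearized Equation}

The corner flow has $\theta=\pi/6$ and $P=e^x/2$. We measure the
deviation from it by
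$$h=\log(2P)-x-3u,\qquad g=3\theta-\pi/2.$$
Since $\int K=\pi/2$, Equation \ref{NEK} says that
\begin{equation}\label{HG}
g=K*h',\qquad h'=2we^{-2u-h}\sin\theta-1-3u'.
\end{equation}
The functions $g$ and $h'$ are bounded on $\R$, and $h$ is bounded on the
neck. Define $N=h'+h-g/\sqrt3$. Since $2\sin\theta=1+g/\sqrt3+O(g^2)$, we
have
\begin{align}
N&=-2u-3u'+O(h^2+g^2+u^2+|w-1|)&&\text{on }[-\ell,0],\label{NIN}\\
|N|&\le C\big(1+{\rm dist}(x,[-\ell,0])\big)&&\text{on }\R.\label{NOUT}
\end{align}
Here $|w-1|\le e^{2x}$. By Equation \ref{KHAT}, the linear map
$h\mapsto h'+h-K*h'/\sqrt3$ has the symbol
$$S(z)=1+z-\frac{\tan(\pi z/2)}{\sqrt3}.$$
On the imaginary axis $\re S=1$. Since $h$ grows at most linearly, the
Fourier transform gives
\begin{equation}\label{GREEN}
h=G_0*N,\quad g=G_1*N,\qquad\text{where}\quad
\widehat G_0=\frac1S,\quad\widehat G_1=\frac{\tan(\pi z/2)}S.
\end{equation}
Set $\lambda=-1+i\omega$.

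\begin{lemma}\label{zeros}
The zeros of $S$ with $-11/4\le\re z\le2$ are $\lambda$,
$\overline\lambda$ and $\beta$. They are simple.
\end{lemma}

\begin{proof}
With $k=1+z$, the equation $S=0$ reads $\sqrt3\,k\tan(\pi k/2)=-1$. This
says that $\cos k\vartheta$ is an eigenfunction of $-d^2/d\vartheta^2$ on
$[0,\pi/2]$ for the self-adjoint boundary conditions
$\phi_\vartheta(0)=0$ and $\sqrt3\,\phi_\vartheta(\pi/2)=\phi(\pi/2)$. So
$k^2$ is real. The imaginary solutions are $\pm i\omega$. The even
function $k\tan(\pi k/2)$ has derivative
$(\pi k+\sin\pi k)/(2\cos^2(\pi k/2))$. Hence all solutions are simple,
and the positive ones lie one each in $(1,2),(3,4),\ldots$ The first of
these is $1+\beta$. It exceeds $7/4$ because
$\tan(3\pi/8)<7\sqrt3/4$.
\end{proof}

\begin{lemma}[Convolution]
For $j=0,1$ there are nonzero constants $p_j\in{\bf C}$ and $r_j\in\R$
with the following properties. Suppose that $|F|\le e^{bx}$ on $\R$.
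\begin{enumerate}
\item If $-1<b<\beta$ then $|G_j|*|F|=O(e^{bx})$.
\item If $-11/4<b<-1$ and $e^xF\in L^1$ then
$G_j*F=\re\big(p_j\widehat F(\lambda)e^{\lambda x}\big)+O(e^{bx})$.
\item If $\beta<b<2$ and $e^{-\beta x}F\in L^1$ then
$G_j*F=r_j\widehat F(\beta)e^{\beta x}+O(e^{bx})$.
\end{enumerate}
The implied constants depend only on $b$.
\end{lemma}

\begin{proof}
In the strip of Lemma \ref{zeros}, the function $\widehat G_j$ has
exactly three poles, all simple, and it is $O(1/|z|)$ at infinity. (Note
that $\tan(\pi z/2)\ne0$ at the zeros of $S$.) Removing the principal
parts, we get
$$G_j=\re(p_je^{\lambda x})\,1_{x>0}+r_je^{\beta x}\,1_{x<0}
+\widetilde G_j.$$
The transform of $\widetilde G_j$ is holomorphic and $O(1/|z|)$ on the
closed strip. Shifting the contour and using Plancherel's theorem, we see
that $e^{11x/4}\widetilde G_j$ and $e^{-2x}\widetilde G_j$ are in $L^2$.
So $e^{-bx}\widetilde G_j\in L^1$ for $-11/4<b<2$. The first summand has
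this property for $b>-1$, and the second has it for $b<\beta$. Any
summand with this property contributes $O(e^{bx})$. This proves Statement
1. For Statement 2 it remains to note that
$$\int_{-\infty}^xe^{\lambda(x-y)}F(y)\,dy=
\widehat F(\lambda)e^{\lambda x}-\int_x^\infty e^{\lambda(x-y)}F(y)\,dy,$$
and that the last integral is $O(e^{bx})$. Statement 3 follows in the
same way from the second summand.
\end{proof}

\subsection{A First Decay Estimate}

We measure errors with the weight
$$\mu(x)=e^{-(x+\ell)}+e^{\alpha x}.$$
Its two terms agree at the point $x_*=-\ell/(1+\alpha)$.

\begin{lemma}[Decay]
We have $|h|+|g|\le C\mu^{3/4}$ on $\R$.
\end{lemma}

\begin{proof}
We first show that for each $\epsilon>0$ there is an $R$ such that
$|h|+|g|\le\epsilon$ on $[-\ell+R,-R]$ for all $n$. If not, the
inequality fails at points $x_n$ with $x_n\to-\infty$ and
$x_n+\ell\to\infty$. The functions $\theta(x_n+\cdot)$ and
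$e^{-x_n}P(x_n+\cdot)$ subconverge to a solution of Equation \ref{NEK}
with $\nu=0$, $u=0$, $w=1$ and $ce^x\le P\le Ce^x$. For this solution the
integral of $P'/P$ over any interval of a suitable fixed length $T$ is at
least $1$. Hence $3\theta\ge K(T)>0$. The Corner Theorem gives
$\theta=\pi/6$ and $P=e^x/2$. So $h(x_n)$ and $g(x_n)$ tend to $0$, a
contradiction.

Let $M=\sup(|h|+|g|)/\mu^{3/4}$, which is finite for each $n$. We use
Equations \ref{GLOBAL} and \ref{NIN} on $[-\ell+R,-R]$, recalling that
$u=0$ in Case I, and we use Equation \ref{NOUT} elsewhere. This gives
$|N|\le(C\epsilon M+C_R)\mu^{3/4}$. Statement 1 of the Convolution Lemma,
with $b=-3/4$ and $b=3\alpha/4$, gives $M\le C\epsilon M+C_R$, where $C$
does not depend on $\epsilon$. Now take $\epsilon$ small.
\end{proof}

We will also use the following form of {\it interpolation\/}. Suppose
that a function is $O(\mu^p)$ on the neck and that all its derivatives
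are bounded there. Then each derivative is $O(\mu^{p_1})$ for every
$p_1<p$. This is the Landau--Kolmogorov inequality on unit intervals.

\subsection{The Vorticity Term}

In Case I we set $\kappa=0$. In Case V we set
\begin{equation}\label{KAPPA}
\kappa=-\frac{3\sqrt3}4\,\frac{c_0\gamma(0)}{a_0},\qquad
c_0=\Big(\frac{2a_0^2}3\Big)^{2/3}.
\end{equation}

\begin{lemma}\label{uexp}
On the neck, $u=\kappa e^{x/3}+O(\mu^{4/3})$.
\end{lemma}

\begin{proof}
We only need to consider Case V. Write $i\zeta=re^{i\vartheta}$ with
$|\vartheta|\le\pi/2$, and work on the half-disk $r\le1/2$. The function
$$v=\log\big(r^{2/3}|Z_\zeta|^2/c_0\big)$$
is harmonic, is uniformly bounded on $r=1/2$, and tends to $-\infty$
logarithmically at $0$. On $t=0$ the formula $|Z_\zeta|=a/q$ gives
$v=-2h/3+O(s^2)$. Since $h\ge-C$ there, the maximum principle gives
$v\le C$. Next we compare $\pm v$ with the positive harmonic functions
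$r^{-3/4}\cos(3\vartheta/4)$ and $r^{1/4}\cos(\vartheta/4)$. By the Decay
Lemma, $|v|\le C((\nu/r)^{3/4}+r^{1/4})$. Also
$\gamma(\psi)=\gamma(0)+O(r)$. So Equation \ref{PSI} becomes
$$\Delta\psi=-c_0\gamma(0)r^{-2/3}+E_1+E_2,$$
$$|E_1|\le Cr^{-2/3}\min\big(1,(\nu/r)^{3/4}\big),\qquad
|E_2|\le Cr^{-5/12}.$$
The first term on the right is the Laplacian of
$$\phi=-\tfrac9{16}\,c_0\gamma(0)\,r^{4/3}\big(1+2\cos(4\vartheta/3)\big).$$
On $t=0$ we have $\phi=0$ and $-\phi_t=a_0\kappa|s|^{1/3}$.

Reflect $\psi-\phi$ oddly. By scaling, the Newtonian potential of $E_1$
has gradient $O(\nu^{1/3})$. Since $E_2$ is bounded in $L^4$, its
potential is bounded in $C^{1,1/2}$. What remains is a bounded harmonic
function. Hence
$$a(s)-a_0=a_0\kappa s^{1/3}+O(\nu^{1/3}+s^{1/2})$$
for $0\le s\le1/4$. For larger $s$ this is trivial. Finally,
$s=e^x+O(e^{3x})$, and $\mu\ge e^{x_*/3}=\nu^{1/4}$. The lemma follows on
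taking logarithms.
\end{proof}

\subsection{The Expansion}

\begin{lemma}[Neck]
There are bounded sequences $A\in{\bf C}$ and $B\in\R$ such that, on the
neck,
$$g=\re\big(Ae^{\lambda(x+\ell)}\big)+Be^{\alpha x}+E,$$
where $E$ and each of its derivatives is $O(\mu^{6/5})$. In Case V we
have $B=-\sqrt3\,\kappa$.
\end{lemma}

\begin{proof}
Lemma \ref{uexp} and interpolation give
$2u+3u'=3\kappa e^{x/3}+O(\mu^{5/4})$ on the neck. By the Decay Lemma and
Equations \ref{NIN} and \ref{NOUT}, the function $N+3\kappa e^{x/3}$ is
$O(\mu^{5/4})$ on all of $\R$. Cut it at $x_*$ into a left piece $N_-$
and a right piece $N_+$. Then
$$N=-3\kappa e^{x/3}+N_-+N_+,\qquad
|N_-|\le Ce^{-5(x+\ell)/4},\qquad|N_+|\le Ce^{5\alpha x/4}.$$
We convolve each term with $G_1$.
\begin{itemize}
\item Since $S(1/3)=1$, we have $\widehat G_1(1/3)=1/\sqrt3$. So the
first term gives $-\sqrt3\,\kappa e^{x/3}$.
\item By Equation \ref{NOUT}, $\int e^{x+\ell}|N_-|\le C$. Statement 2 of
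the Convolution Lemma, translated by $\ell$, gives
$\re(Ae^{\lambda(x+\ell)})+O(\mu^{5/4})$ with $A$ bounded.
\item In Case V we have $5\alpha/4<\beta$, so Statement 1 gives
$G_1*N_+=O(\mu^{5/4})$. In Case I we have
$\int e^{-\beta x}|N_+|\le C$ by Equation \ref{NOUT}, so Statement 3
gives $Be^{\beta x}+O(\mu^{5/4})$ with $B$ bounded.
\end{itemize}
Thus $E=O(\mu^{5/4})$. Interpolation takes care of the derivatives.
\end{proof}

\section{The Two Coefficients}

We may assume that $A\to A_*$ and $B\to B_*$. Here we show that these
limits are nonzero, except that $B_*=0$ in Case V when $\gamma(0)=0$.

\subsection{The Inner Coefficient}

\begin{lemma}[Oscillation]
$A_*\ne0$.
\end{lemma}

\begin{proof}
In this proof $P,h,g,N$ belong to the inner limit $\Theta$. They satisfy
Equations \ref{HG} and \ref{GREEN} with $u=0$ and $w=1$. As
$x\to-\infty$ we have $h=-x+O(1)$ and $N=O(|x|)$. As $x\to+\infty$, the
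Decay Lemma and the Neck Lemma give
$$|h|+|g|=O(e^{-3x/4}),\qquad
g=\re(A_*e^{\lambda x})+O(e^{-6x/5}).$$
Since $N=O(h^2+g^2)$ for $x\ge0$, we have $N=O(e^{-3x/2})$ on $\R$.
Statement 2 of the Convolution Lemma shows that
$A_*=p_1\widehat N(\lambda)$.

Suppose that $A_*=0$. Then $\widehat N(\lambda)=0$, and the same
statement gives $|h|+|g|=O(e^{-3x/2})$. Hence $N=O(e^{-13x/5})$ on $\R$.
Since $13/5<11/4$, one more application gives
$$|h|+|g|=O(e^{-13x/5}).$$
In particular $h$ and $g$ have finite norm, where
$$\|F\|^2=\int_\R e^{5x}F^2\,dx.$$
We compare the norms of $h$, $g$ and $f=e^h-1=2e^{-x}P-1$.

{\bf First comparison:}
The transforms $\widehat h$ and $\widehat g$ are holomorphic for
$-13/5<\re z<0$. From $g=K*h'$ we get
$\widehat g=\tan(\pi z/2)\,\widehat h$ for $-1<\re z<0$, and so on the
whole strip by analytic continuation. On the line $\re z=-5/2$ we have
$|\tan(\pi z/2)|=1$. By Plancherel's theorem,
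\begin{equation}\label{ONE}
\|g\|=\|h\|.
\end{equation}

{\bf Second comparison:}
We have $f'+f=2\sin\Theta-1$. Also $f=O(e^{-x})$ as $x\to-\infty$, so $f$
and $f'$ have finite norm. On the line $\re z=-5/2$ we have
$|1+z|\ge3/2$. This gives Hardy's inequality
$\|f\|\le\frac23\|f'+f\|$. Since $|2\sin\Theta-1|\le\frac23|g|$,
\begin{equation}\label{TWO}
\|f\|\le\tfrac49\,\|g\|.
\end{equation}

{\bf Third comparison:}
Lemma \ref{twelve} says that $h\ge-\log6$. The function $(e^h-1)/h$ is
increasing in $h$, so
\begin{equation}\label{THREE}
\|f\|\ge\frac5{6\log6}\,\|h\|.
\end{equation}

Now $5/(6\log6)>0.46>4/9$. So Equations \ref{ONE}, \ref{TWO} and
\ref{THREE} force $h\equiv0$. But $h\to+\infty$ as $x\to-\infty$.
\end{proof}

\subsection{The Outer Coefficient}

In Case V, Equation \ref{KAPPA} and Lemma \ref{normal} show that
$B_*\ne0$ exactly when $\gamma(0)\ne0$. For Case I we need the following
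result, which is essentially McLeod's theorem \cite{M1}.

\begin{lemma}\label{outer}
In Case I we have $B_*\ne0$.
\end{lemma}

\begin{proof}
Now let $P,h,g,N$ and $f=e^h-1$ belong to the outer limit $\theta_*$. As
$x\to+\infty$ the functions $h,N$ grow at most linearly and $f,g,h'$ are
bounded. By the Decay Lemma and Equation \ref{NIN}, we have
$N=O(e^{3\beta x/2})$ on $\R$. Statement 3 of the Convolution Lemma and
the Neck Lemma give $B_*=r_1\widehat N(\beta)$.

Suppose that $B_*=0$. Then $h,g,f,h',f'$ are all $O(e^{3\beta x/2})$, so
their transforms converge at $\beta$. Equations \ref{ROOTS}, \ref{KHAT}
and \ref{HG} give
$\widehat g(\beta)=\sqrt3\,(1+\beta)\widehat h(\beta)$. On the other hand
$h\le f$, and the concavity of the sine gives
$$f'+f=2w\sin\theta_*-1<2\sin\theta_*-1\le g/\sqrt3.$$
Hence
$(1+\beta)\widehat h(\beta)\le(1+\beta)\widehat f(\beta)
<\widehat g(\beta)/\sqrt3$, a contradiction.
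\end{proof}

\section{The Gibbs Theorem and the Vorticity Theorem}

\subsection{The Tail of a Long Wave}

When $L_*=\infty$, convergence on compact sets says nothing about the far
end of the wave. We show that there are no inflection points there. The
idea is to freeze the boundary condition at the point of interest. The
resulting error changes sign just once, at that point.

\begin{lemma}[Tail]
Suppose that we are in Case I and $L_*=\infty$. Then there is some $T_1$
such that $\theta_s<0$ on $[T_1,L)$ for all large $n$.
\end{lemma}

\begin{proof}
Here $H\to\pi/2$. By Equation \ref{BERN} and the Cauchy--Riemann
equations, on $t=0$ we have
$$\theta_t=V\theta,\qquad V=\frac{\sin\theta}{3\theta P}.$$
Since $|\cot\theta-1/\theta|\le\theta$ and $\sin\theta\ge2\theta/\pi$,
\begin{equation}\label{VDEC}
(\log V)_s\le\theta\Big(|\theta_s|-\frac2{\pi P}\Big).
\end{equation}

We first check that $3P(\infty)>H$ for the outer limit. This is the known
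fact that solitary waves are supercritical \cite{AT}, and we give a
direct proof. We omit the stars in this paragraph. If $3P(\infty)\le H$
then $\theta$ is integrable on the top side, so $\theta$ and $\theta_s$
tend to $0$ by Lemma \ref{deriv}. By Equation \ref{VDEC}, $V$ eventually
decreases to a limit which is at least $1/H$. The function
$M(s)=\int_{-H}^0(t+H)\theta\,dt$ is positive and tends to $0$. But
$M_{ss}=(1-HV)\theta(s,0)$, so $M$ is eventually concave. This is
impossible.

Returning to the sequence, we get $T_0$ and $\epsilon>0$ such that
$V\le(1-\epsilon)/H$ for $s\ge T_0$ and large $n$. For a small fixed
$k>0$, the harmonic functions $e^{\pm ks}\sin(k(t+H+k))$ are positive on
the closed strip, and they are strict supersolutions of the boundary
condition for $s\ge T_0$. The maximum principle gives
$\theta\le Ce^{-ks}$ for $T_0\le s<L$. (When $L=\infty$ we add an
arbitrarily small multiple of the growing barrier.) Hence $P\le C$, and
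by Lemma \ref{deriv} $\theta_s$ is uniformly small for large $s$. By
Equation \ref{VDEC} there is a fixed $T\ge T_0$ such that $V$ decreases
on $[T,L)$.

Fix $s_1\in[T+1,L)$. Let $\phi_1,\phi_2,\ldots$ be the orthonormal
eigenfunctions of
$$-\phi_{tt}=k_j^2\phi,\qquad\phi(-H)=0,\qquad\phi_t(0)=V(s_1)\phi(0).$$
These are multiples of $\sin(k_j(t+H))$. Since
$0<V(s_1)\le(1-\epsilon)/H$, they are uniformly bounded, we can take
$\phi_1\ge c(t+H)$, and
$$k_1\ge c,\qquad(j-1)\pi<k_jH<(j-\tfrac12)\pi.$$
The coefficients $b_j(s)=\int\theta\phi_j\,dt$ satisfy
$$-\partial_s^2b_j+k_j^2b_j=\phi_j(0)\,W,\qquad
W(s)=\big(V(s)-V(s_1)\big)\theta(s,0).$$
Let $\Gamma_j$ be the Dirichlet Green's function of
$-\partial_s^2+k_j^2$ on $(T,L)$. Then
$$b_j(s)=b_j(T)\frac{\sinh k_j(L-s)}{\sinh k_j(L-T)}
+\phi_j(0)\int_T^L\Gamma_j(s,\xi)W(\xi)\,d\xi.$$
When $L=\infty$, the quotients here and below mean $e^{-k_j(s-T)}$. For
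$\xi<s_1$ we have $W(\xi)\ge0$ and $\partial_s\Gamma_j(s_1,\xi)<0$. For
$\xi>s_1$ both signs are reversed. So the integral has non-positive
derivative at $s_1$. The function $\theta_s(s_1,\cdot)$ is smooth and
vanishes at $-H$, so its eigenfunction expansion converges in the Sobolev
norm of order one, and hence uniformly. Therefore
$$\theta_s(s_1,0)\le-\sum_jb_j(T)\,\phi_j(0)\,k_j\,
\frac{\cosh k_j(L-s_1)}{\sinh k_j(L-T)}.$$
We have $|b_j(T)|\le C$, and $b_1(T)\ge c$ because the outer limit is
positive. So the first term of the sum is at least
$ce^{-\pi(s_1-T)/(2H)}$, while the others add up to
$O(e^{-\pi(s_1-T)/H})$. The first term wins once $s_1-T$ exceeds a fixed
constant.
\end{proof}

\subsection{The Count}

Let $F$ be either $g$ or $g'$. The number of zeros of $F$ on $\R$ is
${\cal J}$ in the first case and ${\cal I}$ in the second. By the Neck
Lemma,
$$F=\re\big(A_1e^{\lambda(x+\ell)}\big)+B_1e^{\alpha x}+O(\mu^{6/5})$$
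on the neck, and we may differentiate this formula. Here $(A_1,B_1)$ is
$(A,B)$ or $(\lambda A,\alpha B)$. We fix a large $R$ and cut the line
into five pieces.
\newline
\newline
{\bf The oscillating piece:\/} On $[-\ell+R,x_*-R]$ we have
$$e^{x+\ell}F=|A_1|\cos\big(\omega(x+\ell)+\arg A_1\big)+O(e^{-R/5})$$
in the $C^1$ norm. By the Oscillation Lemma, $|A_1|\ge c$. So, away from
the endpoints, $F$ has exactly one zero near each zero of the cosine.
These zeros are simple and there are no others. The number of zeros on
this piece is
\begin{equation}\label{COUNT}
\frac\omega\pi(x_*+\ell)+O(1)=
\frac\omega\pi\,\frac\alpha{1+\alpha}\,\ell+O(1).
\end{equation}
For $\alpha=1/3$ the coefficient of $\ell$ is $\omega/4\pi$. This proves
the lower bounds in both theorems.

For the upper bounds we may assume, by \S 5.2, that $B_*\ne0$. We show
that the other four pieces carry $O(1)$ zeros. We use a consequence of
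Rolle's theorem. If functions converge smoothly on a compact interval to
an analytic function which is not identically zero, then their numbers of
zeros are eventually bounded.
\newline
\newline
{\bf The tip:\/} The piece $x\le-\ell+R$ lies in $0\le s/\nu\le e^R$.
There $\theta$ converges smoothly, as a function of $s/\nu$, to $\Theta$.
This limit is analytic, vanishes at $0$, and is positive to the right of
$0$. So neither $\Theta-\pi/6$ nor its derivative is identically zero.
\newline
\newline
{\bf The crossover:\/} Along a subsequence, the functions
$e^{-\alpha x_*}F(x_*+y)$ converge smoothly for $|y|\le R$ to
$\re(A_2e^{\lambda y})+B_2e^{\alpha y}$, where $A_2$ and $B_2$ are
nonzero. This limit is analytic and not identically zero.
\newline
\newline
{\bf The quiet piece:\/} On $[x_*+R,-R]$ we have
$e^{-\alpha x}F=B_1+O(e^{-\alpha R/5})$. There are no zeros here.
\newline
\newline
{\bf The body:\/} The outer limit $\theta_*$ is analytic on $(0,2L_*)$.
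It is not constant, because $3\theta_*-\pi/2\sim B_*e^{\alpha x}$ as
$x\to-\infty$. If $L_*<\infty$ then the piece $x\ge-R$ lies in a fixed
compact subinterval of $(0,2L_*)$, and we are done. If $L_*=\infty$ then
the same argument handles the part where $s\le T_1$. By the Tail Lemma,
the remaining part contains no zero of $g'$ and at most one zero of $g$.
\newline

So Equation \ref{COUNT} counts all the zeros of $F$, up to a bounded
error. By the reduction in \S 2.1, both theorems follow.

\end{document}
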